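\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\JH}{\operatorname{JH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\bP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\La}{\Lambda}
\newcommand{\rbar}{\overline r}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\Qb}{\overline Q}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
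\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The exact range of multiplicity one]{The exact range of multiplicity one at full congruence level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $v$ a place above $p\geq5$, with arbitrary ramification. Let $\rbar$ be a modular mod $p$ Galois representation satisfying the Taylor--Wiles hypotheses, whose restriction $\rhobar$ at $v$ is not a twist of an extension of the trivial character by the cyclotomic character. We give a necessary and sufficient condition on $\rhobar$ for the corresponding eigenspace in the mod $p$ cohomology of Shimura curves, with full congruence level at $v$ and minimal level elsewhere, to be multiplicity free. If $k_v\neq\F_p$, the condition is that every Serre weight of $\rhobar$ be regular or Steinberg. When the condition holds, the eigenspace at any tame level is a sum of copies of the Breuil--Pa\v{s}k\={u}nas representation $D_0(\rhobar)$.
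\end{abstract}

\maketitle

\section{Introduction}

Let $p\geq5$ be a prime and $F$ a totally real field. Let $v|p$ be a place with ramification index $e$ and residue field $k_v$ of order $q=p^f$. A modular representation $\rbar:G_F\to\GL_2(\overline\F_p)$ cuts out a smooth representation $\pi$ of $\GL_2(F_v)$ in the mod $p$ cohomology of a tower of Shimura curves. One expects $\pi$ to correspond to $\rhobar=\rbar|_{G_{F_v}}$ under a mod $p$ Langlands correspondence. Much of what is known about $\pi$ rests on its invariants under the kernel $K(1)$ of $\GL_2(\cO_{F_v})\to\Gamma:=\GL_2(k_v)$.

For a set $W$ of Serre weights and $\sigma\in W$, let $D_{0,\sigma}$ be the largest subrepresentation of the injective envelope of $\sigma$ such that $D_{0,\sigma}/\sigma$ has no constituent in $W$. Put $D_0(W)=\bigoplus_{\sigma\in W}D_{0,\sigma}$, and write $D_0(\rhobar)$ when $W$ is the set $W(\rhobar)$ of weights of $\rhobar$. This construction is due to \cite[\S13]{BP}. For $p$ unramified and $\rhobar$ generic, \cite{Breuil} shows that $\pi$ contains $D_0(\rhobar)$. Building on \cite{EGS}, Le--Morra--Schraen \cite{LMS} and Hu--Wang \cite{HW} proved that $\pi^{K(1)}\cong D_0(\rhobar)$ at minimal level if $\rhobar$ is moreover tame. In particular $\pi^{K(1)}$ is then multiplicity free. Le \cite{Le} treated sufficiently generic wild $\rhobar$, and \cite{BHHMS,Wang} allow nonminimal level under stronger genericity conditions. All these results assume $e=1$.

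We remove the restriction on $e$, and replace genericity by a condition which is also necessary. A Serre weight is a twist of $\bigotimes_j\Sym^{r_j}$ with $0\leq r_j\leq p-1$, where $j$ runs over the embeddings of $k_v$. It is \emph{regular} if no $r_j$ equals $p-1$, and \emph{Steinberg} if all do.

\begin{defin}\label{def:regular}
If $f\geq2$, we call $\rhobar$ \emph{regular} if every weight in $W(\rhobar)$ is regular or Steinberg. If $f=1$, we call $\rhobar$ \emph{regular} if no twist of it has a Breuil--Kisin module whose Frobenius has cokernel of length less than $e$.
\end{defin}

For $F_v=\Q_p$, this says that $\rhobar$ is not a twist of an unramified representation. The global terminology of the next theorem is explained in \S\ref{sec:global}.

\begin{thm}\label{thm:intro}
Suppose that $\rbar$ satisfies the Taylor--Wiles hypotheses, that $\pi\neq0$, and that $\rhobar$ is not a twist of an extension of the trivial character by the cyclotomic character.
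\begin{enumerate}
\item If $\rhobar$ is regular, then $D_0(\rhobar)$ is multiplicity free, and at any tame level $\pi^{K(1)}\cong D_0(\rhobar)^{\oplus d}$ for some $d\geq1$. At minimal level, $d=1$.
\item If $\rhobar$ is not regular, then at minimal level $\pi^{K(1)}$ is not multiplicity free.
\end{enumerate}
\end{thm}

Regular representations are plentiful (Remark \ref{rem:examples}). They include all $\rhobar$ which are generic in the sense of \cite{BP}. For any $e$, they include all $\rhobar$ whose semisimplification is, on inertia, a twist of $\prod_j\omega_j^{a_j}\oplus1$ with $e\leq a_j\leq p-1-e$, where the $\omega_j$ are the fundamental characters, as well as the irreducible analogues of these. Even for $e\geq p$, each regular weight is a weight of some regular $\rhobar$.

\begin{remark}
The local hypothesis in Theorem \ref{thm:intro} concerns only Steinberg weights, which are projective and split off from $\pi^{K(1)}$. For an excluded $\rhobar$ we do not determine their multiplicities. The complementary summand is zero if $\rhobar$ is tr\`es ramifi\'ee, and otherwise Corollary \ref{corr:D0} and Theorem \ref{thm:failure} still apply to it. We also do not determine the isomorphism class of $\pi^{K(1)}$ in case (2).
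\end{remark}

The submodule structure of projective envelopes, on which \cite{LMS} is based, plays no role in the proof. As in \cite{Le}, we patch integral projective envelopes over deformation rings which combine several tame types. We show that for regular $\rhobar$ the Breuil--Kisin models of all tame types come from one family of lattice chains. It follows that these rings are complete intersections in a single local model, apart from one boundary case with $f=1$. For large $e$ the supports of the patched modules of Serre weights are singular, so the usual argument for freeness \cite{Diamond97} applies only at an extreme weight. We propagate freeness from that weight to the others, and then to projective envelopes by a Gorenstein variant of the numerical criterion of \cite{Diamond97}. The local models are those of \cite{PR03,Kisin,CL,CEGS1}, and our estimates sharpen those used to bound Kisin varieties in \cite{Kisin,PR09}. For $F_v=\Q_p$, part (2) reflects the familiar doubling of weight one forms in weight $p$ \cite{Gross}.

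Section \ref{sec:weights} arranges weights and types in a grid. Section \ref{sec:flags} proves the rigidity of lattice chains, and Section \ref{sec:rings} computes the deformation rings. Sections \ref{sec:patch} and \ref{sec:failure} prove the two halves of the theorem for patching functors. Section \ref{sec:global} contains the application to Shimura curves.

\subsection{Notation}
Let $\F$ be a finite field of characteristic $p$, enlarged when necessary, and let $\cO=W(\F)$. This ring is unramified even when $F_v$ is not. The embeddings $\iota_j:k_v\to\F$, $j\in\Z/f$, are numbered so that $\iota_j^p=\iota_{j-1}$. We identify $\F$-valued characters with their Teichm\"uller lifts.

Let $R$ be the universal lifting $\cO$-algebra of $\rhobar$. For a tame inertial type $\tau$, let $R^\tau$ be its reduced $\cO$-flat quotient classifying potentially Barsotti--Tate lifts of type $\tau$. Let $\sigma(\tau)$ be the associated irreducible representation of $\Gamma$ over $\cO[1/p]$. It is a character if $\tau$ is scalar. The Hodge type is parallel, so $R^\tau$ and the moduli spaces used below are defined over $\cO$. The results that we quote about them descend from larger coefficient rings.

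By \cite[Theorem A]{GK} and \cite{GLS}, there are integers $\mu_\sigma\geq0$, nonzero exactly for $\sigma\in W(\rhobar)$, such that the Hilbert--Samuel multiplicities satisfy
\begin{equation}\label{eq:BM}
\mult(R^\tau/p)=\sum_{\sigma\in\JH(\overline{\sigma(\tau)})}\mu_\sigma .
\end{equation}
As the decomposition map is surjective, these equations for tame $\tau$ determine $\mu_\sigma$ for all non-Steinberg $\sigma$. Let $W^\circ(\rhobar)$ be the set of non-Steinberg weights of $\rhobar$. We always assume that it is nonempty. Equivalently, $\rhobar$ is not tr\`es ramifi\'ee \cite[Lemma A.4]{CEGS1}.

The normalizations of $\sigma(\tau)$ in the literature differ by the automorphism $g\mapsto{}^tg^{-1}$ of $\Gamma$, which does not affect our statements. We fix one in \S\S\ref{sec:weights}--\ref{sec:flags}, and normalize $W(\rhobar)$ by (\ref{eq:BM}).

\section{Weights and types}\label{sec:weights}

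This section gives a form of the extension graph of \cite[\S2]{LMS} which includes the nongeneric weights.

Fix $h\in\Z^{\Z/f}$ and put $\zeta=\prod_j\iota_j^{h_j}$. A \emph{vertex} is an element $n\in\{0,\dots,p\}^{\Z/f}$. It is \emph{interior} if $0<n_j<p$ for all $j$. A \emph{cube} is an element $c\in\{0,\dots,p-1\}^{\Z/f}$, identified with the set of vertices $\prod_j\{c_j,c_j+1\}$. Put $\nu(a,i)=a$ for $i$ even and $\nu(a,i)=p-a$ for $i$ odd. For a vertex $n$, set
\[
i_j=n_j+h_j+1,\qquad r_j=\nu(n_j,i_{j-1})-1,\qquad d_j=\tfrac12(pi_{j-1}-n_j-r_j-1),
\]
\[
\sigma_n=\bigotimes_j(\Sym^{r_j}\otimes{\det}^{d_j})\circ\iota_j .
\]
If some $r_j$ is $-1$, then $\sigma_n=0$ and we call $n$ a \emph{phantom}, a word borrowed from \cite{CEGS2}. We call $n$ \emph{Steinberg} if $\sigma_n$ is, and \emph{proper} if it is neither a phantom nor Steinberg. Note that $\sigma_n$ is a regular weight if and only if $n$ is interior.

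Identify tame characters of inertia with $\Z_{(p)}/\Z$ in the usual way, so that $1/(q-1)$ corresponds to $\iota_0$. A tame type for which $\sigma(\tau)$ has central character $\zeta$ is then an unordered pair $\{\alpha,\beta\}$, stable under multiplication by $q$, with $\alpha+\beta\equiv s_0$. Here the $s_j\in\Q$ are defined by $ps_{j-1}-s_j=h_j$. List the rational numbers congruent to $p^j\alpha$ or $p^j\beta$, with multiplicity, as a nondecreasing sequence $(w_j(i))_{i\in\Z}$. We number it so that $w_j(i)+w_j(i+1)=s_j+i$. Then $w_j(i+2)=w_j(i)+1$. Put $\theta_j=w_j(1)-w_j(0)$, and let $c$ be the unique cube with $c_j\leq p\theta_{j-1}\leq c_j+1$. We have
\begin{equation}\label{eq:jumps}
w_j(c_j+h_j)=c_j+pw_{j-1}(0),\qquad w_j(c_j+h_j+1)=pw_{j-1}(1),
\end{equation}
because the right hand sides are consecutive terms with the correct sum.

Conversely, for a given cube the equations (\ref{eq:jumps}) have a unique solution. It satisfies $0\leq\theta_j\leq1$, since $\theta_{j-1}$ is $(c_j+\theta_j)/p$ or $(c_j+1-\theta_j)/p$ according as $c_j+h_j$ is even or odd. We thus have a bijection $c\mapsto\tau_c$ from cubes to types with central character $\zeta$. Write $V_c=\sigma(\tau_c)$, and call $c$ \emph{scalar} if $\tau_c$ is.

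The \emph{shift at $j$} subtracts $1$ from $h_j$, adds $p$ to $h_{j+1}$, and replaces $n_{j+1}$ by $p-n_{j+1}$. Substitution in the formulas shows that it preserves $\zeta$, the weight of a vertex and the type of a cube.

\begin{prop}\label{prop:JH}
If $c$ is not scalar, then $\overline V_c^{\,\mathrm{ss}}=\bigoplus_{n\in c}\sigma_n$. If $V_c$ is a character $\chi$, then $\bigoplus_{n\in c}\sigma_n=\chi\oplus\chi\St$, and after shifts $c=0$ and all $h_j$ are even. The map $n\mapsto\sigma_n$ is a bijection from non-phantom vertices to Serre weights with central character $\zeta$.
\end{prop}

\begin{proof}
Suppose that $c_j+h_j$ is odd for an even number of $j$. This holds for scalar $c$, since then all $\theta_j\in\{0,1\}$. After shifts, $c_j+h_j=2k_j$ for all $j$. By (\ref{eq:jumps}), $\tau_c=\eta\oplus\eta'$ with $\eta=\prod\iota_j^{k_j}$ and $\eta'=\prod\iota_j^{k_j-c_j}$. For $n\in c$ and $J=\{j:n_{j-1}=c_{j-1}\}$, our formula becomes
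\[
\sigma_n=(\eta'\circ\det)\otimes\bigotimes_{j\notin J}\Sym^{n_j-1}\circ\,\iota_j\otimes\bigotimes_{j\in J}(\Sym^{p-1-n_j}\otimes{\det}^{n_j})\circ\iota_j .
\]
If $\eta\neq\eta'$, this is Diamond's list of constituents, indexed by $J$; see \cite[\S3]{EGS} or \cite[Appendix A]{CEGS2}. If $\eta=\eta'$, further shifts give $c=0$, and only the two constant vertices contribute.

In the remaining case $\tau_c$ is cuspidal. The constituents of $\overline V_c$ are obtained by descent from the same list with $f$ replaced by $2f$ (\emph{loc.~cit.}), and our formulas commute with this replacement.

Surjectivity of $n\mapsto\sigma_n$ follows. If $\sigma_n\cong\sigma_{n'}\neq0$, then $r_j=r_j'$ and $d_j-d'_j=pk_{j-1}-k_j$ for some integers $k_j$. Since $2d_j+r_j=pi_{j-1}-i_j+h_j$, we get $i_j-i'_j=2k_j$. Now $r_j=r'_j$ gives $n=n'$.
\end{proof}

Call a cube \emph{good} if it is not scalar and has two opposite non-phantom vertices. Then $V_c$ is a principal series or a regular cuspidal type in the sense of \cite{EGS}. A cube with some $c_j\notin\{0,p-1\}$ is good. Indeed, the condition that $r_{j'}\geq0$ at a vertex and at its opposite prescribes at most the parity of $n_{j'}-n_{j'-1}$, and it is empty for $j'=j$.

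For a proper vertex $m$, let $P_m$ be the projective envelope of $\sigma_m$ over $\cO[\Gamma]$. Brauer reciprocity gives $P_m[1/p]=\bigoplus_{c\ni m}V_c$. When $c\ni m$ is fixed, we let $L_m$ be the image of $P_m$ in $V_c$. Up to scaling, it is the unique lattice with cosocle $\sigma_m$.

\begin{prop}\label{prop:gauge}
Let $c$ be good and let $l,m,n\in c$ be proper.
\begin{enumerate}
\item If $L_m$ is scaled to lie in $L_n$ but not in $pL_n$, then
\[[L_n/L_m:\sigma_l]=\#\{j:l_j=n_j\neq m_j\}.\]
\item We have $[L_m/(P_m\cap V_c):\sigma_l]=\#\{j:l_j=m_j\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is the computation of gauges in \cite[Theorems 5.1.1 and 5.2.4]{EGS}, with subsets $J$ and vertices matched as above.

For (2), put $L'=P_m\cap V_c$. The order $\End(P_m)\subset\prod_{c'\ni m}\cO$ is self-dual for the form $\sum_{c'}\lambda_{c'}\lambda'_{c'}\dim V_{c'}/\#\Gamma$, inherited from the group ring. Since $\#\Gamma/\dim V_c\in q\cO^\times$, we get $\Hom(P_m,L')=q\Hom(P_m,L_m)$. The module $L'/p\subset P_m/p$ has socle $\sigma_m$. Hence $L'$ contains every lattice $L$ with $\Hom(P_m,L)\subset\Hom(P_m,L')$. Scale $L_l\subset L_m$ as in (1). Then $p^kL_l\subset L'$ if and only if $k+\#\{j:l_j\neq m_j\}\geq f$. The least such $k$ is $[L_m/L':\sigma_l]$.
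\end{proof}

\begin{lem}\label{lem:irregular}
If $\sigma$ is neither regular nor Steinberg, then $D_0(\{\sigma\})$ is not multiplicity free.
\end{lem}

\begin{proof}
Write $\sigma=\sigma_n$, and let $m\neq n$ be the nearest interior vertex. Every cube containing $n$ contains $m$. Let $b$ be the number of these cubes. The injective envelope of $\sigma$ is $\mathcal I=P_n/p$. Both the commutative local ring $B=\End(\mathcal I)$ and its module $H=\Hom(P_m,\mathcal I)$ have dimension $b$. The module $H$ is not faithful, as it is killed by $\mathcal I\to\sigma\to\mathcal I$. So $H$ does not embed in the injective envelope of the residue field of $B$, and $\dim H[\m_B]\geq2$. Thus $\sigma_m$ occurs at least twice in $\mathcal I[\m_B]$. On the other hand $\Hom(\mathcal I[\m_B],\mathcal I)=B/\m_B$, so $\sigma$ occurs there once.
\end{proof}

\section{Flags in \'etale $\varphi$-modules}\label{sec:flags}

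Here we describe Breuil--Kisin models of all tame types in the same terms, and prove that they are unique under a simple condition. Choose $h$ so that $\zeta$ is the central character of the weights of $\rhobar$.

Fix a uniformizer of $F_v$ and compatible $p$-power roots of it. Let $G_\infty$ be the absolute Galois group of the field they generate over $F_v$. Let $E_j\in\cO[u]$ be the Eisenstein polynomial of the uniformizer, embedded by $\iota_j$. For a finite local $\cO$-algebra $A$, rank two representations $\rho$ of $G_\infty$ over $A$ are equivalent to \'etale $\varphi$-modules $\cM=\cM(\rho)$. These are families of free $A((u))$-modules $\cM_j$ of rank two, with maps $\Phi:\cM_{j-1}\to\cM_j$ which are semilinear for $u\mapsto u^p$ and take bases to bases. For a lattice $\La$, we write $\Phi\La$ for the $A[[u]]$-span of its image.

A \emph{model of type $\tau$} of $\cM$ is a Breuil--Kisin module giving rise to $\cM$, with descent data of type $\tau$ and satisfying the determinant condition of \cite[\S4.2]{CEGS1}. We normalize so that $\alpha\in\Z_{(p)}/\Z$ is the character by which inertia acts on $u^{-\alpha}$ in the component $j=0$. We use the following results of \cite[\S\S2.3, 4, 5]{CEGS1}, \cite[Theorem 1.1]{CEGS2} and \cite{CEGS3}, which build on \cite[\S2]{Kisin}.

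\begin{thm}\label{thm:CEGS}
Let $\tau$ run over the tame types.
\begin{enumerate}
\item The image of $R$ in $\prod_\tau R^\tau$ is topologically generated by matrix entries of elements of $G_\infty$.
\item There is an $\cO$-flat projective $R^\tau$-scheme $Y^\tau$ with $Y^\tau[1/p]=\Spec R^\tau[1/p]$, whose completion along the closed fibre classifies liftings of $\rhobar|_{G_\infty}$ with a model of type $\tau$.
\item $R^\tau[1/p]$ is regular and $R^\tau/p$ is generically reduced.
\item The stack $\mathcal C^\tau$ of models of type $\tau$ in characteristic $p$ maps properly onto a stack $\mathcal Z^\tau$, whose $\overline\F$-points are the representations with a potentially Barsotti--Tate lift of type $\tau$. Both are equidimensional of dimension $ef$. The irreducible components of $\mathcal Z^\tau$ are indexed by $\sigma\in\JH(\overline{\sigma(\tau)})$, and the points of the component $\mathcal Z(\sigma)$ are the representations having $\sigma$ as a weight.
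\end{enumerate}
\end{thm}

We write $R^c$ and $Y^c$ when $\tau=\tau_c$. A \emph{chain} in $\cM_j$ is a sequence of lattices of the form
\[
\La_j^{2k}=u^k\langle x_j,y_j\rangle,\qquad\La_j^{2k+1}=u^k\langle x_j,uy_j\rangle\qquad(k\in\Z).
\]
Any such basis $x_j,y_j$ is called \emph{adapted}. A \emph{flag} $\La$ is a family of chains such that, in adapted bases, $\Phi:\cM_{j-1}\to\cM_j$ has determinant in $u^{h_j}E_jA[[u]]^\times$. Renumbering the $j$-th chain by $i\mapsto i+1$ corresponds to the shift at $j$. For $0\leq a\leq p$, put
\[
N_j^a=\langle\Phi x_{j-1},u^a\Phi y_{j-1}\rangle=\Phi\La^1_{j-1}+u^a\Phi\La^0_{j-1}.
\]
The flag has \emph{type $c$} if $N_j^a\subset\La_j^{a+h_j}$ for all $j$ and $a\in\{c_j,c_j+1\}$. It then gives maps of free $A$-modules of rank one
\begin{align*}
z_j(c_j)&:N_j^{c_j}/N_j^{c_j+1}\to\La_j^{c_j+h_j}/\La_j^{c_j+h_j+1},\\
z_j(c_j+1)&:N_j^{c_j+1}/uN_j^{c_j}\to\La_j^{c_j+h_j+1}/\La_j^{c_j+h_j+2}.
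\end{align*}
In any bases, their product is a unit multiple of $E_j(0)$, hence of $p$. Moreover $z_j(a)=0$ if and only if $N_j^a\subset\La_j^{a+h_j+1}$.

\begin{lem}\label{lem:dictionary}
If $c$ is not scalar, models of type $\tau_c$ are the same as flags of type $c$. Suppose that $c=0$ and all $h_j$ are even. Then a flag of type $c$ is the same as a model $(\La_j^0,u^{-h_j/2}\Phi)$ of type $\tau_c$, together with Frobenius stable lines $\La^1_j/u\La_j^0$. Frobenius acts on these lines by $z_j(1)$ and on the quotients by $z_j(0)$.
\end{lem}

\begin{proof}
A lattice $\fM_j\subset\cM_j[u^{1/(q^2-1)}]$ stable under inertia is determined by its isotypic parts, that is, by the filtration $(\cM_j\cap u^w\fM_j)_w$. It has type $\tau_c$ when the jumps are the $w_j(i)$. If $c$ is not scalar, this filtration is a chain and $\fM_j=\langle u^{-w_j(1)}x_j,u^{-w_j(0)}y_j\rangle$. The filtration attached to $\Phi\fM_{j-1}$ has jumps at $c_j+pw_{j-1}(0)$ and $pw_{j-1}(1)$, where its values are $N_j^{c_j}$ and $N_j^{c_j+1}$. By (\ref{eq:jumps}), the inclusion $\Phi\fM_{j-1}\subset\fM_j$ amounts to the two inclusions defining type $c$. The determinant condition says that $u$ has characteristic polynomial $E_j$ on both cokernels. This is our condition on $\det\Phi$, and it implies that the height is at most one. The scalar case is immediate from the definitions.
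\end{proof}

For the rest of the section the coefficients are a field. Put
\[
I_j(\La)=\{a:N_j^a\subset\La_j^{a+h_j+1}\},\qquad I(\La)=\prod_jI_j(\La).
\]
A flag has type $c$ if and only if $c$ meets $I(\La)$. One direction follows from $z_j(c_j)z_j(c_j+1)=0$, and the other from $uN_j^a\subset N_j^{a+1}\subset N_j^a$.

For $0\neq b\in\cM_j$, let $\deg b$ be the largest $i$ with $b\in\La^i_j$. Every nonzero vector is a power of $u$ times a member of an adapted basis. Therefore $a\in I_j(\La)$ if and only if
\begin{equation}\label{eq:lower}
\deg\Phi b\geq p\deg b+h_j+1-\nu(a,\deg b)\qquad\text{for all }0\neq b\in\cM_{j-1},
\end{equation}
and it suffices to check this on one adapted basis. The inequality for $x_{j-1}$ is an upper bound on $a$, and that for $y_{j-1}$ is a lower bound. So $I_j(\La)$ is an interval. If it is nonempty, then
\begin{equation}\label{eq:upper}
\deg\Phi b>p\deg b+h_j\quad\Longrightarrow\quad
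\begin{cases}0\in I_j(\La)&\text{if $\deg b$ is even,}\\ p\in I_j(\La)&\text{if $\deg b$ is odd.}\end{cases}
\end{equation}

\begin{defin}
A flag $\La$ is \emph{rigid} if $I(\La)$ contains an interior vertex and one of the following holds:
\begin{enumerate}[(i)]
\item every vertex of $I(\La)$ is interior;
\item $f=1$, $h$ is even, and $\deg\Phi b\leq p\deg b+h+1$ for all $b\neq0$.
\end{enumerate}
In case (ii), if $0\in I(\La)$, the vertex $1$ and the scalar cube $\{0,1\}$ are called \emph{exceptional}. So are $p-1$ and $\{p-1,p\}$ if $p\in I(\La)$. A shift exchanges these two situations, so we will only discuss the first.
\end{defin}

\begin{exam}\label{ex:point}
Given a vertex $n$ and chains $\La_j$, choose a basis $b_j,b_j'$ of $\La_j^{i_j}$ with $b'_j\in\La_j^{i_j+1}$. Define $\Phi$ by $\Phi x_{j-1}=b_j$ and $u^{n_j}\Phi y_{j-1}=b_j+u^{e-1}b'_j$. Then $\La$ is a flag with $I(\La)=\{n\}$. It is rigid if $n$ is interior.
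\end{exam}

\begin{prop}\label{prop:unique}
Let $\La$ be rigid. If $\La'$ is a flag in the same module and $I(\La')$ contains a non-Steinberg vertex $n$, then $\La'=\La$.
\end{prop}

\begin{proof}
Write $\det\La_j'^0=u^{k_j}\det\La_j^0$. The determinant conditions give $k_j=pk_{j-1}$, so all $k_j$ vanish. If $\La'\neq\La$, the bounded function $\delta=\deg'-\deg$ therefore takes a value $\delta(b)\geq1$.

In case (i), we apply (\ref{eq:lower}) to $\La'$ and (\ref{eq:upper}) to $\La$. For $b\in\cM_{j-1}$ this gives
\[
\delta(\Phi b)\geq p\delta(b)+1-\nu(n_j,\deg'b)\geq p(\delta(b)-1)+1 .
\]
By boundedness, $\delta=1$ on all iterates of $b$, and all inequalities used are equalities. From $\nu(n_j,\deg'b)=p$ we get $\deg'b\equiv n_j+1\pmod2$. Hence
\[\deg'\Phi b=p\deg'b+h_j+1-p\equiv i_j\pmod 2.\]
The next iterate gives $\nu(n_{j+1},i_j)=p$, that is, $r_{j+1}=p-1$. This holds for every $j$, so $n$ is Steinberg, a contradiction.

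In case (ii), $n$ is interior and $\delta(\Phi b)\geq p\delta(b)-\nu(n,\deg'b)\geq p(\delta(b)-1)+1$. Again equality holds for all iterates. Thus $\nu(n,\deg'b)=\nu(n,\deg'\Phi b)=p-1$ and $\deg'\Phi b=p\deg'b+h+2-p$. These two degrees have opposite parity, so $n=p-n=p-1$, which is absurd.
\end{proof}

We also need an infinitesimal version. Let $A$ be a finite local $\cO$-algebra and let $0\neq\epsilon\in A$ be killed by $\m_A$. Two flags in a module over $A$ which agree modulo $\epsilon$ differ by $1+\epsilon\xi$, where $\xi=(\xi_j)$ is a family of linear endomorphisms of the residual modules. Define linear maps $\eta_j$ by $\eta_j\Phi=\xi_j\Phi-\Phi\xi_{j-1}$. If both flags satisfy an inclusion $N_j^a\subset\La_j^i$, then residually $\eta_jN_j^a\subset\La_j^i$.

\begin{lem}\label{lem:tangent}
Let $\La$ be rigid, let $n\in I(\La)$ be interior, and let $\xi,\eta$ be related as above.
\begin{enumerate}
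\item If $n$ is not exceptional and $\eta_jN_j^{n_j}\subset\La_j^{n_j+h_j}$ for all $j$, then $\xi$ preserves $\La$.
\item If $n=1$ is exceptional and $\eta N^1\subset\La^h$, then $\xi$ preserves $\La^0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ be the largest amount by which some $\xi_j$ lowers degrees, and suppose that $k\geq1$. Let $b\in\{x_{j-1},y_{j-1}\}$ satisfy $\deg\xi b=\deg b-k$. Put $\nu=\nu(n_j,\deg b)\leq p-1$. In (1), the identity $\Phi\xi b=\xi\Phi b-\eta\Phi b$ gives
\[
\deg\Phi\xi b\geq p\deg b+h_j+1-\nu-k=p\deg\xi b+h_j+1+\big((p-1)k-\nu\big).
\]
In case (i) this contradicts (\ref{eq:upper}). In case (ii) it forces $k=1$ and $\nu=p-1$, and then $n$ is exceptional by (\ref{eq:upper}).

In (2) the first inequality holds with $\max(k,2)$ in place of $k$. So (ii) gives $pk\leq\nu+\max(k,2)$. Hence $k=1$ and $\nu\geq p-2>1$, which rules out $b=y$. Thus $\xi x$ and $\xi y$ lie in $\La^0$.
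\end{proof}

\section{Deformation rings}\label{sec:rings}

We now embed the deformation spaces of all the types containing a given weight in one local model.

Let $\overline\La$ be any flag in $\cM(\rhobar)$, put $I=I(\overline\La)$, and let $n\in I$ be interior. Consider liftings of $\rhobar|_{G_\infty}$ together with a flag which lifts $\overline\La$ and satisfies $N_j^{n_j}\subset\La_j^{n_j+h_j}$ for all $j$. This functor commutes with fibre products. Its tangent space is finite dimensional, since a sufficiently small $u$-adic change of $\Phi$ is undone by a change of adapted bases. So it is represented by a complete Noetherian local ring $Q_n$.

Let $z_j^+,z_j^-\in Q_n$ be the images of $\Phi x_{j-1}$ and $u^{n_j}\Phi y_{j-1}$ in $\La_j^{n_j+h_j}/\La_j^{n_j+h_j+1}\cong Q_n$. They form a row of a matrix with determinant in $pQ_n^\times$, so $p\in(z_j^+,z_j^-)$. For a cube $c\ni n$, let $\varepsilon_j$ be $+$ if $c_j=n_j$ and $-$ otherwise. Flags of type $c$ are classified by
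\[Q^c=Q_n/(z_j^{\varepsilon_j})_j,\]
and $z_j^{-\varepsilon_j}=z_j(n_j)$ in $Q^c$ up to a unit. For $l\in c\cap I$, the ring $\Qb_l=Q^c/(z_j(l_j))_j$ classifies flags with $N_j^{l_j}\subset\La_j^{l_j+h_j+1}$. It depends only on $l$.

\begin{prop}\label{prop:model}
\begin{enumerate}
\item $Q_n$ is a complete intersection. For every choice of signs, $p$ and the $z_j^{\varepsilon_j}$ form a regular sequence.
\item $\Qb_l$ is a domain. It is regular if all $\overline\La_j^{\,l_j+h_j+1}/\overline N_j^{\,l_j}$ are cyclic $\F[[u]]$-modules.
\item $Q^c$ is a normal domain. The ring $Q^c/p$ is reduced, with distinct irreducible components $\Spec\Qb_l$, $l\in c\cap I$.
\end{enumerate}
\end{prop}

\begin{proof}
For a monic polynomial $E$, let $\mathrm{Gr}_E$ classify lattices $\La$ containing $N=A[u]^2$ such that $u$ has characteristic polynomial $E$ on the locally free $A$-module $\La/N$. By \cite[Theorem 4.1]{PR03}, it is smoothly equivalent to an open part of the scheme of matrices with characteristic polynomial $E$. Thus $\mathrm{Gr}_{E_j}$ is a flat local complete intersection over $\cO$ with smooth generic fibre. Over $\F$, the scheme $\mathrm{Gr}_{u^k}$ is a geometrically integral normal Schubert variety of dimension $k$, smooth where $\La/N$ is cyclic.

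Let $Z_j\to\mathrm{Gr}_{E_j}$ be the $\bP^1$-bundle of lines $\La'/u\La\subset\La/u\La$. Add to our deformation problem a basis of each $N_j^{n_j}/uE_j$ which modulo $u$ spans the same two lines as $\Phi x_{j-1}$ and $u^{n_j}\Phi y_{j-1}$. These lines are intrinsic, as $n$ is interior. We obtain a power series ring over $Q_n$, and a map from its formal spectrum to $\prod_jZ_j$. This map is formally smooth. Indeed, in adapted bases a deformation is given by matrices for the inclusions $N_j^{n_j}\subset\La_j^{n_j+h_j}$, subject only to the determinant condition. They can be lifted so as to match any lifting of the point of $\prod_j Z_j$.

It remains to study $Z_j$. It is a flat local complete intersection whose special fibre is integral of dimension $e+1$. Each of the loci $z_j^\pm=0$ is therefore a flat Cartier divisor. Its generic fibre is that of $\mathrm{Gr}_{E_j}$, since there $N/u=\La/u$. On this divisor, either of the two conditions $z_j(a)=0$ says that $p=0$, that one of the two lattices defines a point of $\mathrm{Gr}_{u^{e-1}}$, and that the other is arbitrary. So each cuts out a $\bP^1$-bundle over $\mathrm{Gr}_{u^{e-1}}$. These two varieties are distinct and cover the special fibre. Where one $z_j(a)$ is invertible, the other generates $(p)$. Hence the special fibre is generically reduced and Cohen--Macaulay, so it is reduced.

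Now take the product over $j$ and complete. Normality of $Q^c$ follows from Serre's criterion.
\end{proof}

For the rest of this section and the next, $\overline\La$ is rigid. The set $I^\circ$ of interior vertices of $I$ is a nonempty product of intervals. If $n$ is its smallest element, then $\Qb_n$ is regular. Indeed, $u^{n_j}\Phi y_{j-1}$ has degree $i_j$ if $n_j-1\notin I_j$, and degree $i_j+1$ otherwise by (ii). In both cases it does not lie in $u\overline\La_j^{\,i_j}$.

\begin{thm}\label{thm:rings}
\begin{enumerate}
\item $R^c\neq0$ if and only if $c$ meets $I^\circ$. In that case $R^c=Q^c$, unless $c$ is exceptional.
\item If $n\in I^\circ$ is not exceptional, then $R$ and $Q_n$ have the same image in $\prod_{c\ni n}R^c$.
\item If $n=1$ is exceptional, $c=\{0,1\}$ and $c'=\{1,2\}$, then $R^c$ is formally smooth and $R^c/p=\Qb_1$. The image of $R$ in $R^c\times R^{c'}$ is $R^c\times_{\Qb_1}R^{c'}$.
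\item $W^\circ(\rhobar)=\{\sigma_n:n\in I^\circ\}$.
\end{enumerate}
\end{thm}

\begin{proof}
A nonscalar cube has no Steinberg vertex. By Proposition \ref{prop:unique}, the only possible model of $\rhobar$ of that type, over any extension of $\F$, is $\overline\La$.

Let $c$ be scalar, normalized as in Lemma \ref{lem:dictionary}. On a model of $\rhobar$, each Frobenius map is singular modulo $u$. Choosing lines in the kernels gives a flag $\La'$ with $(1,\dots,1)\in I(\La')$. So $\La'=\overline\La$, and the model is again unique. If $c$ is not exceptional, the $z_j(0)$ are invertible. Then in any deformation of the model the stable lines lift uniquely, as the nilpotent part of Frobenius modulo $u$.

This proves the first assertion of (1), and shows that $Y^c=\Spec Q^c$ for nonexceptional $c$ meeting $I^\circ$. The map $R^c\to Q^c$ is injective by Theorem \ref{thm:CEGS}(2). If $n\in I^\circ$ is not exceptional, Lemma \ref{lem:tangent}(1) shows that a tangent vector to $Q_n$ is determined by its representation of $G_\infty$. So $Q_n$ is topologically generated by matrix entries of $G_\infty$. This gives $R^c=Q^c$ for $c\ni n$, and (2) follows from Theorem \ref{thm:CEGS}(1).

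Now let $n=1$ be exceptional. A tangent vector to $Q^{c'}$ with trivial representation does not move $\La^0$, by Lemma \ref{lem:tangent}(2). Nor does it move $\La^1/u\La^0$, which must be the kernel of the rank one map $\Phi:\La^0/u\to\La^h/u$. Hence $R^{c'}=Q^{c'}$.

A model of type $\tau_c$ together with any line is a flag satisfying $N^1\subset\La^h$. Apply Lemma \ref{lem:tangent}(2) inductively on the length of the coefficient ring, choosing the lines at each step to agree modulo $\epsilon$. We find that a lifting has at most one model of type $\tau_c$, so $Y^c=\Spec R^c$. We also find that if the lifting has a flag $\La$ of type $c'$ as well, then this model is $\La^0$. In that case $N^1=uN^0+N^2\subset\La^{h+2}$, so $\La$ is a point of $\Qb_1$.

Conversely, for a point of $\Qb_1$ we have $p=0$, and $\La^0$ is a model of type $\tau_c$. Every such model with $p=0$ arises in this way, by taking the kernel of Frobenius modulo $u$. Thus $R^c\otimes_RR^{c'}=\Qb_1=R^c/p$, and this ring is regular. This proves (3) and completes (1).

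In all cases $\mult(R^c/p)=\sum_{n\in c\cap I^\circ}\mult(\Qb_n)$. Part (4) follows from the uniqueness of the solution of (\ref{eq:BM}).
\end{proof}

\begin{remark}\label{rem:smooth}
If $n$ is the smallest element of $I^\circ$ and $c=n-(1,\dots,1)$, then $R^c/p=\Qb_n$. So $R^c$ is formally smooth.
\end{remark}

\section{Patched modules of projective envelopes}\label{sec:patch}

In this section we identify the fibre of a patching functor with a sum of copies of the Breuil--Pa\v{s}k\={u}nas representation.

Let $A$ now be a complete Noetherian local flat $\cO$-algebra with residue field $\F$. Put $R_\infty=R\widehat\otimes_\cO A$, with maximal ideal $\m_\infty$. Consider finitely generated $\cO[\Gamma]$-modules with central character $\zeta$ and no Steinberg subquotient. Following \cite[\S6]{EGS}, a \emph{patching functor} is an exact $\cO$-linear functor $M$ from these to finitely generated $R_\infty$-modules with the following properties.
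\begin{itemize}
\item If $L\subset V_c$ is a lattice and $\sigma\in\JH(\overline V_c)$, then $M(L)$ and $M(\sigma)$ are maximal Cohen--Macaulay, possibly zero, over $R^c\widehat\otimes A$ and $(R^c\widehat\otimes A)/p$ respectively.
\item $M(\sigma)=0$ for $\sigma\notin W^\circ(\rhobar)$.
\end{itemize}
It is \emph{minimal} if $A$ is formally smooth and each $M(L)[1/p]$ is an invertible $(R^c\widehat\otimes A)[1/p]$-module. Let $\Pi$ be the representation, in the same category, defined by
\[
\Hom_\Gamma(V,\Pi)=(M(V)/\m_\infty)^\vee .
\]

Choose a power series subring $\cO[[t]]=\cO[[t_1,\dots,t_g]]$ over which $A$ is finite. Then $M$ is also a patching functor over $R[[t]]$. For $l\in I^\circ$, the action of $R$ on $M(\sigma_l)$ factors through every $R^c$ with $c\ni l$. By Theorem \ref{thm:rings}, it factors through $\Qb_l$. Let $\fp_l$ be the kernel of $R^c[[t]]\to\Qb_l[[t]]$. The localization of $R^c[[t]]$ at $\fp_l$ is a discrete valuation ring with uniformizer $p$. The exact functor $M(-)_{\fp_l}$ kills every constituent of $\overline V_c$ other than $\sigma_l$.

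\begin{lem}\label{lem:compare}
Let $c$ be good, $n\in c\cap I^\circ$ and $J\subset\Z/f$. Let $L'\subset L$ be lattices in $V_c$ such that $[L/L':\sigma_l]=\#\{j\in J:l_j=n_j\}$ for all $l\in c\cap I^\circ$. Then $M(L')=\prod_{j\in J}z_j(n_j)\cdot M(L)$.
\end{lem}

\begin{proof}
Both sides are maximal Cohen--Macaulay, hence reflexive, over the normal domain $R^c[[t]]$. They agree after inverting $p$, so it suffices to compare them at each $\fp_l$. Put $k=[L/L':\sigma_l]$. The quotients of $L'+p^kL$ by $L'$ and by $p^kL$ do not involve $\sigma_l$. Hence $M(L')_{\fp_l}=p^kM(L)_{\fp_l}$. Finally, $z_j(n_j)$ has valuation $1$ at $\fp_l$ if $l_j=n_j$, and valuation $0$ otherwise.
\end{proof}

\begin{prop}\label{prop:free}
There is an integer $r\geq0$ with the following properties.
\begin{enumerate}
\item If $c$ meets $I^\circ$ and $L\subset V_c$ is a lattice, then $M(L)$ has generic rank $r$ over $R^c[[t]]$.
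\item For $n\in I^\circ$, the module $M(\sigma_n)$ is free of rank $r$ over $\Qb_n[[t]]$.
\item If $c$ is good and meets $I^\circ$, then the $R_\infty$-modules $M(L_m)$, for $m\in c$ proper, are isomorphic to each other. They are free of rank $r$ over $R^c[[t]]$.
\end{enumerate}
\end{prop}

\begin{proof}
Localizing at $\fp_n$ shows that $M(L)$ and $M(\sigma_n)$ have the same generic rank for $n\in c\cap I^\circ$. As $I^\circ$ is a product of intervals, (1) follows.

Let $c$ be good and $n\in c\cap I^\circ$. By Proposition \ref{prop:gauge}(1) and Lemma \ref{lem:compare},
\[
M(L_m)=\prod_{j:\,m_j\neq n_j}z_j(n_j)\cdot M(L_n).
\]
This gives the isomorphisms in (3). The elements $z_j(n_j)$ are not units, and the kernel of $L_n\to\sigma_n$ is $pL_n+\sum_{m\neq n}L_m$. Hence $M(L_n)$ and $M(\sigma_n)$ need the same number of generators over $R[[t]]$.

Two adjacent vertices of $I^\circ$ lie in a common good cube. So this number is independent of $n\in I^\circ$. At the smallest vertex $\Qb_n$ is regular, so $M(\sigma_n)$ is free by the Auslander--Buchsbaum formula, and the number is $r$. A module of generic rank $r$ with $r$ generators over a domain is free.
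\end{proof}

For a proper vertex $m$, let $T_m$ be the image of $R$ in $\prod_{c\ni m}R^c$. If no cube containing $m$ meets $I^\circ$, then $T_m$ and $M(P_m)$ are zero.

\begin{thm}\label{thm:free}
If $T_m\neq0$, then $M(P_m)$ is free of rank $r$ over $T_m[[t]]$.
\end{thm}

\begin{proof}
Since $P_m$ embeds in a sum of lattices in the $V_c$, the ring $R$ acts on $M(P_m)$ through $T_m$. Let $n$ be the vertex of $I^\circ$ nearest to $m$, and put $J=\{j:m_j=n_j\}$. A cube containing $m$ meets $I^\circ$ if and only if it contains $n$.

If $J$ is empty, there is only one such cube. It has the opposite proper vertices $m$ and $n$, so it is good. Then $M(P_m)=M(L_m)$ is free.

If $m=n=1$ is exceptional, Proposition \ref{prop:gauge}(2) shows that $P_1$ is the fibre product over $\sigma_1$ of a character and of $L_1\subset V_{\{1,2\}}$. Their patched modules are free of rank $r$. Lifting a basis of $M(\sigma_1)$ to both, we conclude by Theorem \ref{thm:rings}(3).

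In all other cases $n$ is not exceptional and $J\neq\emptyset$. Choose $c\ni m,n$ with $c_j\notin\{0,p-1\}$ for some $j\in J$, so that $c$ is good. We claim that
\[
T_m=Q_n/\big(z_j^+z_j^-\ (j\in J),\ z_j^{\varepsilon_j}\ (j\notin J)\big).
\]
By Proposition \ref{prop:model}(1), the right side is an $\cO$-flat complete intersection. Since $p\in(z_j^+,z_j^-)$, its generic fibre is the disjoint union of those of the $R^{c'}$ with $c'\ni m,n$. The claim follows from Theorem \ref{thm:rings}(2). In particular $T=T_m[[t]]$ is reduced and Gorenstein.

Put $T'=R^c[[t]]$ and $\gamma=\prod_{j\in J}z_j^{-\varepsilon_j}$. The element $\gamma$ kills the kernel of $T\to T'$ and is nonzero in $T'$. Identify $M(L_m)$ with $T'^r$. Every $l\in c\cap I^\circ$ has $l_j\neq m_j$ for $j\notin J$. So Proposition \ref{prop:gauge}(2) and Lemma \ref{lem:compare} give $M(P_m\cap V_c)=\gamma T'^r$. There is therefore a well defined map
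\[
M(P_m\cap V_c)\to T^r,\qquad\gamma\overline a\mapsto\gamma a\quad(a\in T^r).
\]
The module $M(P_m/(P_m\cap V_c))$ is filtered by patched modules of lattices in types, so it is maximal Cohen--Macaulay over $T$. As $T$ is Gorenstein, $\Ext^1_T(-,T)$ vanishes on it. Our map thus extends to $\psi:M(P_m)\to T^r$.

Compare the reduction $M(P_m)\to T'^r$ of $\psi$ with the projection onto $M(L_m)$. The two maps agree on $M(P_m\cap V_c)$. After inverting $p$, both vanish on the summands belonging to the other types. Hence they are equal, and $\psi$ is surjective by Nakayama's lemma. The source of $\psi$ is maximal Cohen--Macaulay, of rank $r$ at every generic point of $T$. So $\psi$ is also injective.
\end{proof}

\begin{corr}\label{corr:D0}
If $\cM(\rhobar)$ has a rigid flag and $M\neq0$, then $\Pi\cong D_0(W^\circ(\rhobar))^{\oplus d}$ for some $d\geq1$, and $d=1$ if $M$ is minimal. The representation $D_0(W^\circ(\rhobar))$ is multiplicity free. Its constituents are the $\sigma_m$ for the proper vertices $m$ which lie in a cube meeting $I^\circ$.
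\end{corr}

\begin{proof}
Let $n\in I^\circ$ lie in a good cube. The three modules $M(P_n)\twoheadrightarrow M(L_n)\twoheadrightarrow M(\sigma_n)$ need the same number of generators over $R[[t]]$. So these maps are isomorphisms modulo $\m_\infty$. Hence $[\Pi:\sigma_n]=\dim\Hom(\sigma_n,\Pi)$, and by Proposition \ref{prop:free}(3) this number $d$ is independent of $n$. Thus $\Pi$ has socle $\bigoplus_{n\in I^\circ}\sigma_n^{\oplus d}$, and these weights do not occur in the quotient by the socle. This gives an embedding $\Pi\subset D^{\oplus d}$, where $D=D_0(W^\circ(\rhobar))$.

By exactness $M(\operatorname{soc}D)=M(D)$. So every map $\operatorname{soc}D\to\Pi$ extends to $D$, and $D^{\oplus d}$ embeds in $\Pi$ (this is the argument of \cite{Breuil}). Therefore $\Pi\cong D^{\oplus d}$.

Apply this to $M$ viewed over $R[[t]]$. Then $d=r$, and $[D^{\oplus r}:\sigma_m]$ is the number of generators of $M(P_m)$. By Theorem \ref{thm:free}, it is $r$ if $T_m\neq0$ and $0$ otherwise. If $M$ is minimal, we may take $A=\cO[[t]]$, and $d=r=1$.
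\end{proof}

\section{Regularity and the failure of multiplicity one}\label{sec:failure}

We drop the assumption that a rigid flag exists. We show that it is equivalent to regularity, and that multiplicity one fails without it.

\begin{lem}\label{lem:components}
Let $\La$ be a flag in $\cM(\rhobar)$ and let $n\in I(\La)$ be proper. If $n$ is interior, then $\sigma_n\in W^\circ(\rhobar)$. Otherwise $W^\circ(\rhobar)$ contains a weight which is not regular.
\end{lem}

\begin{proof}
Choose a nonscalar cube $c\ni n$. For $l\in c$, let $\mathcal C_l\subset\mathcal C^{\tau_c}$ be the closed locus where all $z_j(l_j)$ vanish. In adapted bases, its points are given by arbitrary tuples of matrices over $\overline\F[[u]]$ with determinants of valuation $e-1$. So $\mathcal C_l$ is irreducible, as $\mathrm{Gr}_{u^{e-1}}$ is. These loci cover $\mathcal C^{\tau_c}$, and by Example \ref{ex:point} none is contained in another. They are therefore its irreducible components.

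Suppose that $l$ is a phantom, say with $r_{j+1}=-1$. Then $N_{j+1}^{l_{j+1}}$ is homothetic to $\Phi\La_j^{i_j}$. So the condition $l\in I(\La)$ does not involve the line $\La_j^{i_j+1}/u\La_j^{i_j}$. The fibres of $\mathcal C_l\to\mathcal Z^{\tau_c}$ thus have positive dimension, and the image is not a component.

The number of non-phantom $l$ equals the number of components of $\mathcal Z^{\tau_c}$. So the images of these $\mathcal C_l$ are the components, each occurring once. If $l$ is interior, the image is $\mathcal Z(\sigma_l)$, by Example \ref{ex:point} and Theorem \ref{thm:rings}(4). The remaining $l$ must correspond to the weights which are not regular.
\end{proof}

For $f=1$, Definition \ref{def:regular} says that $\rhobar$ fails to be regular exactly when there are a lattice $\fM\subset\cM(\rhobar)$ and an integer $k$ with $\Phi\fM\subset u^k\fM$ of colength less than $e$. After shifts, every chain with $\La^0=\fM$ is then a flag. The colength is $h+e-2k$, so $2k>h$. We obtain a projective line $\ell=\bP(\fM/u\fM)$ of flags, all satisfying
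\begin{equation}\label{eq:small}
N^0\subset\La^{h+1}\ \text{ if $h$ is odd},\qquad N^0\subset\La^{h+2}\ \text{ if $h$ is even}.
\end{equation}

\begin{prop}\label{prop:regular}
$\rhobar$ is regular if and only if $\cM(\rhobar)$ has a rigid flag.
\end{prop}

\begin{proof}
Suppose that there is a rigid flag. If $f\geq2$, apply Theorem \ref{thm:rings}(4). If $f=1$, any flag satisfying (\ref{eq:small}) has a non-Steinberg vertex in $I$, namely $0$ or $1$ respectively. A line of such flags would contradict Proposition \ref{prop:unique}.

Conversely, let $\rhobar$ be regular. It has a model of some tame type. As in the proof of Theorem \ref{thm:rings}, this gives a flag $\La$ with a non-Steinberg vertex $n\in I(\La)$.

Let $f\geq2$, and suppose that $\La$ is not rigid. Changing one coordinate if necessary, we may take $n$ to be neither interior nor Steinberg. Suppose that $r_{j+1}=-1$ for some $j$. As in the last proof, we may move the line $\La_j^{i_j+1}/u\La_j^{i_j}$ freely. Choose a sign so that $0<n_j\pm1<p$. Make the line contain the image of $\Phi x_{j-1}$ if the sign is $+$, and of $u^{n_j}\Phi y_{j-1}$ if it is $-$. Then $n_j\pm1\in I_j(\La)$. Replacing $n_j$ by $n_j\pm1$ gives $r_{j+1}=p-1$ and $0\leq r_j\leq p-2$, and leaves the other $r_{j'}$ unchanged. Repeating this, we reach a proper vertex which is not interior. By Lemma \ref{lem:components}, this contradicts regularity.

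Let $f=1$. If $h$ is odd, then $0\in I(\La)$ or $p\in I(\La)$ would give a lattice, $\La^0$ or $\La^1$, with colength $e-1$. So (i) holds. If $h$ is even, then $n$ is interior. By (\ref{eq:lower}), a vector violating (ii) would give $\Phi\La^0\subset\La^{h+2}$ or $\Phi\La^1\subset\La^{p+h+2}$, with colength $e-2$. So (ii) holds.
\end{proof}

\begin{remark}\label{rem:examples}
Up to scalars and a twist, a split $\rhobar$ is given by $\Phi x_{j-1}=u^{a_j}x_j$ and $\Phi y_{j-1}=y_j$. Then $h_j=a_j-e$ and $I_j=[a_j-e+1,a_j+e]\cap[0,p]$. So $\rhobar$ is regular if $e\leq a_j\leq p-1-e$ for all $j$. For irreducible $\rhobar$, one exchanges $x_0$ and $y_0$ on the right hand sides, and the condition at $j=0$ becomes $e+1\leq a_0\leq p-e$. In both cases $W^\circ(\rhobar)$ has $(2e)^f$ elements. For $e=1$, these ranges contain those of \cite[Definition 11.7]{BP}.

If $\rhobar^{\mathrm{ss}}$ is regular, so is $\rhobar$. For $f\geq2$, use $W(\rhobar)\subset W(\rhobar^{\mathrm{ss}})$ \cite{GLS}. For $f=1$, pass from a lattice to its associated graded. Finally, for every $e$, Example \ref{ex:point} gives a regular $\rhobar$ with any prescribed regular weight.
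\end{remark}

\begin{thm}\label{thm:failure}
If $M$ is minimal and $\rhobar$ is not regular, then $\Pi$ is not multiplicity free.
\end{thm}

\begin{proof}
Write $A=\cO[[t]]$ and suppose that $\Pi$ is multiplicity free. Then each $M(P_m)$ is cyclic, and hence $M(L_m)\cong R^c[[t]]$ for every $c\ni m$. The multiplicities of the $M(\sigma)$ solve (\ref{eq:BM}), so $M(\sigma)\neq0$ for $\sigma\in W^\circ(\rhobar)$.

\emph{The case $f\geq2$.} Choose $\sigma_n\in W^\circ(\rhobar)$ which is not regular. Let $\fp$ be a generic point of the support of $M(\sigma_n)$, with residue field $\kappa$. For each $c\ni n$, the module $M(L_n/p)_\fp$ has length one by Theorem \ref{thm:CEGS}(3). So $M(-)_\fp$ kills all constituents of $P_n/p$ other than $\sigma_n$. Hence $M(\sigma_n)_\fp=M(D)_\fp$ for $D=D_0(\{\sigma_n\})$.

Let $\Pi_\fp$ be the $\kappa[\Gamma]$-module representing $V\mapsto\Hom_{R_\infty}(M(V),\kappa)$. A nonzero map $\sigma_n\to\Pi_\fp$ extends to $D$, so $D\otimes\kappa$ embeds in $\Pi_\fp$. By Lemma \ref{lem:irregular}, some $M(P_m)\otimes\kappa$ has dimension at least two. This contradicts cyclicity.

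For $f=1$ we use the line $\ell$ of (\ref{eq:small}) and the good cube $c=\{1,2\}$. On $Y^c$, the map $\Phi$ identifies $\La^1/\La^2$ with $N^2/uN^1$. So $z(2)$ is a map of line bundles $\La^1/\La^2\to\La^{h+2}/\La^{h+3}$.

\emph{The case $f=1$, $h$ even.} Every flag in $\ell$ has $1\in I$, so $\ell\subset Y^c$. The restriction of $z(2)$ to $\ell$ is a section of $\mathcal Hom(\cO_\ell(-1),\cO_\ell(1))=\cO_\ell(2)$, so it has a zero. By Lemma \ref{lem:components}, both $\sigma_1$ and $\sigma_2$ are weights of $\rhobar$. These are the graded pieces of $pL_1\subset L_2\subset L_1$. Applying $M$ and setting $t=0$, we get $p=gg'$ with $g$ and $g'$ in the maximal ideal of $R^c$.

By Proposition \ref{prop:model}, the completed local ring of $Y^c$ at a closed point of $\ell$ is a domain with reduced special fibre, in which each of $z(1),z(2)$ is prime or a unit. As $z(1)z(2)$ is a unit times $gg'$, the element $z(2)$ is associate to exactly one of $g,g'$. Both alternatives are open conditions, so one of them holds along all of $\ell$. Then the divisor of $z(2)$ is principal near $\ell$. This is impossible, since it has degree two on $\ell$.

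\emph{The case $f=1$, $h$ odd.} The source and target of $z(2)$ are now the same line bundle, so $z(2)$ is a global function on $Y^c$. The ring $R^c$ is Cohen--Macaulay, because $M(L_1)\cong R^c[[t]]$. By Theorem \ref{thm:CEGS}(3) it is normal, and so $z(2)\in R^c$ by Theorem \ref{thm:CEGS}(2).

Let $B$ be the matrix of $u^{-(h+1)/2}\Phi$ on $\fM$. Its determinant has valuation $e-1$. Such matrices form an irreducible family, which contains $\operatorname{diag}(1,-u^{e-1})$. After enlarging $\F$, we can therefore deform $B$ within this family over a power series ring $\F[[s]]$, so that $B\bmod u$ has two distinct eigenvalues in $\F[[s]]$. Each of the two saturated eigenlines defines a flag with $N^1\subset\La^{h+2}$. This is a point of $Y^c$ at which $z(2)$ is the corresponding eigenvalue. The two points have the same underlying lifting, hence the same image in $\Spec R^c$. This contradicts $z(2)\in R^c$.
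\end{proof}

\section{Global applications}\label{sec:global}

We finally apply these results to automorphic forms. The setting is that of \cite[\S5]{LMS}, without its conditions at $p$.

The \emph{Taylor--Wiles hypotheses} are that $\rbar$ is modular, that $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that for $p=5$ this restriction does not have projective image $A_5$. Let $D$ be a quaternion division algebra over $F$, split at the places above $p$ and at no more than one infinite place. We fix the central character to be the Teichm\"uller lift of the one determined by $\det\rbar$.

A \emph{tame level} consists of a sufficiently small compact open subgroup $K^v$ of $(D\otimes_F\mathbf A_F^{\infty,v})^\times$, and a smooth representation of $K^v$ on a finite free $\cO$-module, compatible with the central character. Take the limit, over all levels at $v$, of the spaces of mod $p$ automorphic forms with these coefficients if $D$ is definite. If $D$ is indefinite, take the limit of the spaces $\Hom_{G_F}(\rbar,H^1_{\text{\'et}})$ of the Shimura curves. Then $\pi$ is the subspace killed by the maximal ideal $\m$ attached to $\rbar$. We normalize the twist of $\rhobar$ so that forms containing $\sigma(\tau)$ give points of $R^\tau$.

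\emph{Minimal level} means the following. At places prime to $p$, we use the groups, coefficients and additional Hecke operators of \cite[\S3.3]{BD} and \cite[\S6.5]{EGS}. This presupposes that $\rbar$ is nonscalar at the finite places where $D$ ramifies. At each $w|p$ other than $v$, we use a lattice in a tame type whose potentially Barsotti--Tate lifting ring is formally smooth. Such a type exists if $\rbar|_{G_{F_w}}$ is regular and not tr\`es ramifi\'ee, by Remark \ref{rem:smooth}. This covers the situation of \cite{LMS}.

\begin{prop}\label{prop:global}
There is a patching functor for which $\Pi$ is the complement of the Steinberg summands in $\pi^{K(1)}$. If the level is minimal and $\pi\neq0$, it can be taken to be minimal.
\end{prop}

\begin{proof}
We use the Taylor--Wiles--Kisin construction of \cite[\S6]{EGS} and \cite[\S5]{GK}, which does not depend on the ramification of $p$. The ring $A$ is a power series ring over the completed tensor product of the local lifting rings at the bad places other than $v$. At $w|p$, these are potentially semistable of Hodge type $(0,1)$. The patched modules are free over the ring of diamond operators, or over its reduction, which gives the Cohen--Macaulay property. The construction fixes the determinant at $v$. Since $p$ is odd, unramified twisting identifies each $R^\tau$ with a power series ring in one variable over its fixed determinant quotient, compatibly for all $\tau$. We adjoin this variable to $M$. The vanishing of $M(\sigma)$ for $\sigma\notin W(\rhobar)$ is \cite[Theorem B]{GK}.

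At minimal level, $A$ is formally smooth and $M(L)[1/p]$ has rank one on its support, by \cite[\S6.5]{EGS}. The support is a union of components of $(R^c\widehat\otimes A)[1/p]$. It contains every component, because potentially Barsotti--Tate representations are potentially diagonalizable, so that each component carries a modular lift \cite[\S\S4--5]{GK}.
\end{proof}

\begin{lem}\label{lem:steinberg}
Suppose that $\rhobar$ is not a twist of an extension of the trivial character by the cyclotomic character. For every character $\chi$ of $\Gamma$,
\[\dim\Hom_\Gamma(\chi\St,\pi^{K(1)})=\dim\Hom_\Gamma(\chi,\pi^{K(1)}).\]
Moreover $\chi\St\in W(\rhobar)$ if and only if $\chi\in W(\rhobar)$.
\end{lem}

\begin{proof}
We may assume that $\chi$ has central character $\zeta$. After twisting the action of $\GL_2(F_v)$, we may assume that $\chi$ and the central character are trivial. Let $H$ be the localization at $\m$ of the integral space with Iwahori level at $v$. It is $\cO$-free, and its reduction is the corresponding mod $p$ space. Since $q+1$ is a unit, $H$ is the direct sum of the spaces of weights $1$ and $\St$.

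Let $\alpha$ be the involution acting by $1$ and $-1$ on these summands, and let $\beta$ be the Atkin--Lehner involution. The operator $\alpha\beta-\beta\alpha$ commutes with the Hecke and Galois actions and exchanges the two summands. Its square is $(\alpha\beta+\beta\alpha)^2-4$.

By hypothesis, no eigenform in $H$ is special at $v$. On an unramified one with Hecke eigenvalue $a_v$, the operator $\alpha\beta+\beta\alpha$ is the scalar $2a_v/(q+1)$. If $a_v$ reduced to $\pm1$, the form would be ordinary at $v$, and $\rhobar$ would again be of the excluded shape. So $\alpha\beta-\beta\alpha$ is invertible, which proves the equality. It holds at every level, so the last assertion follows from \cite[Theorem B]{GK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
The hypothesis implies that $\rhobar$ is not tr\`es ramifi\'ee. Let $M$ be as in Proposition \ref{prop:global}. Since $\pi\neq0$ and $K(1)$ is pro-$p$, Lemma \ref{lem:steinberg} shows that $\Pi\neq0$.

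Suppose that $\rhobar$ is regular. By Proposition \ref{prop:regular} and Corollary \ref{corr:D0}, $D_0(W^\circ(\rhobar))$ is multiplicity free and $\Pi\cong D_0(W^\circ(\rhobar))^{\oplus d}$, with $d=1$ at minimal level. By Lemma \ref{lem:steinberg}, each Steinberg weight in $W(\rhobar)$ occurs $d$ times in $\pi^{K(1)}$, and no other Steinberg weight occurs. Since $D_0(\rhobar)$ is the direct sum of $D_0(W^\circ(\rhobar))$ and the Steinberg weights in $W(\rhobar)$, this proves (1). Part (2) is Theorem \ref{thm:failure}.
\end{proof}

\end{document}
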